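\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bg}{\bar g}
\newcommand{\bS}{\bar S}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Local area-rigidity]{Gromov's extremality problem and the local area-rigidity of metrics with non-negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
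Gromov asked which metrics have the property that their scalar curvature cannot be increased without decreasing some area. We solve the local version of this problem for non-negative scalar curvature: in every dimension $m\ge3$, all sufficiently small domains of such a manifold are area-rigid. Competitors have arbitrary topology and need not be spin, and area can be replaced by $(m-1)$-dimensional volume. The order $m-1$ is optimal, since rigidity for $m$-dimensional volume forces an Einstein-type structure.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Llarull \cite{ll}, a metric on the sphere which gives every surface at least its round area, and has at least the round scalar curvature, is round. Gromov \cite{gr1,gr2} asked for criteria to recognize the metrics that share this property. This paper deals with the local form of his question.

Throughout, manifolds have dimension $m\ge3$. We write $S_g$ for the scalar curvature and $H_g=\diver_g\nu/(m-1)$ for the mean curvature of the boundary, where $\nu$ is the outward unit normal. Bars refer to a background manifold $(\overline M,\bg)$. A map with singular values $s_1\ge\dots\ge s_m$ is \emph{$p$-contracting} if $s_1\cdots s_p\le1$ everywhere, that is, if it does not increase $p$-dimensional volumes. This condition becomes weaker as $p$ grows.

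By a \emph{domain} we mean a relatively compact connected open set with non-empty smooth boundary. A domain $\Omega\subset\overline M$ is \emph{$p$-rigid} if every smooth $p$-contracting map $f:(M,g)\to(\overline\Omega,\bg)$, defined on a compact connected $m$-manifold and satisfying
\begin{equation}\label{comp}
\begin{cases}
f \text{ restricts to an isometry } \partial M\to\partial\Omega,\\
S_g\ge\bS\circ f \ \text{ on } M,\qquad H_g\ge\bar H\circ f \ \text{ on }\partial M,
\end{cases}
\end{equation}
is an isometry. For $p=2$ this is \emph{area-rigidity}, which implies area-extremality.

\begin{problem}\label{prob}
Which metrics of non-negative scalar curvature are area-rigid on all sufficiently small domains?
\end{problem}

Extremality or rigidity statements are known in the following settings:
\begin{itemize}
\item[i)] non-negative curvature operator, under an index condition and for spin maps, on closed manifolds (Goette--Semmelmann \cite{gs}) and on manifolds with convex boundary (Lott \cite{lott});
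\item[ii)] $m=4$ and positive sectional curvature, where local area-extremality was proved by spinorial methods (Bettiol--Goodman \cite{bg});
\item[iii)] certain warped products, for distance non-increasing maps (Cecchini--Zeidler \cite{cz}, B\"ar--Brendle--Hanke--Wang \cite{bbhw}, Hu--Liu--Shi \cite{hls});
\item[iv)] Euclidean balls (Miao \cite{miao}) and small spherical caps (Zhang--Zhao \cite{zz}), where no contraction hypothesis is needed.
\end{itemize}
The contraction hypothesis can also be dropped on suitable domains of vacuum static spaces, if $g$ is $C^2$-close to $\bg$ \cite{bm,qy,gw} or conformal to it \cite{hw,qy}. Colombo, Mari and Rigoli \cite{cmr} extended the conformal result to Einstein-type structures. For a general metric, however, some hypothesis on $f$ is necessary: by Corvino's theorem \cite{cor}, the scalar curvature can be increased inside any ball which is not static.

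Each of the above results requires a sign on the sectional curvature or a special structure. Our main theorem shows that the answer to Problem \ref{prob} is: all of them.

\begin{theorem}\label{thm_local}
Let $(\overline M,\bg)$ be a Riemannian manifold of dimension $m\ge3$ with $\bS\ge0$. Every point has a neighbourhood in which all domains are $(m-1)$-rigid, and in particular area-rigid.
\end{theorem}

\begin{corollary}
Let $\mathcal U$ be such a neighbourhood, and let $g$ be a metric on $\overline M$ which equals $\bg$ outside a domain $\Omega\Subset\mathcal U$. If $S_g\ge\bS$ and $g\neq\bg$, then some hypersurface has smaller volume for $g$ than for $\bg$.
\end{corollary}

The hypotheses are scale invariant. Hence Theorem \ref{thm_local} follows, by rescaling normal coordinates, from the next statement. We set $Q_r=(-r,r)^m$ and denote by $\delta$ the Euclidean metric.

\begin{theorem}\label{thm_main}
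For each $m\ge3$ there is $\varepsilon>0$ with the following property. If $\bg$ is a smooth metric on $Q_8$ with $\|\bg-\delta\|_{C^4}\le\varepsilon$ and $\bS\ge0$, then every domain $\Omega\Subset Q_1$ is $(m-1)$-rigid.
\end{theorem}

The order $m-1$ cannot be improved.

\begin{proposition}\label{prop_opt}
If a domain is $m$-rigid, then some non-empty open subset of it carries functions $V>0$ and $\lambda$ with
\begin{equation}\label{etype}
\Hess V-V\,\overline{\Ric}=\lambda\bg .
\end{equation}
In every dimension $m\ge3$ there are metrics with $\bS>0$ for which no domain is $m$-rigid.
\end{proposition}

In terms of $-\log V$, equation \eqref{etype} is an Einstein-type structure in the sense of \cite{cmr}, with $\mu=1$ and constant map.

\begin{remark}
\emph{We do not treat backgrounds with negative scalar curvature, nor Gromov's problem on closed manifolds. The constant $\varepsilon$ is not computed.}
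\end{remark}

Our argument shares a feature with that of \cite{cmr}: a positive potential turns the scalar curvature inequality into one in divergence form, and the errors are then handled by a ground state substitution. There the potential comes from the Einstein-type structure and the competitor is conformal. Here we use a strictly convex weight, which exists on any small set, and the contraction hypothesis pays for the fact that it solves no equation. For small perturbations, weighted integrals of the scalar curvature go back to \cite{fm,bm,qy}.

To handle arbitrary competitors, we glue $M$ into a torus and consider maps to the torus which are almost isometric off a set of small capacity. Using one such map, we subtract the background curvature from $g$. The new metric has almost non-negative scalar curvature in a spectral sense, and the solution of the Geroch conjecture produces from it a better map. We then iterate. The construction of the better map follows the method of minimal graph coordinates of Wang--Zhang \cite{wz}, who extended the stability theorem of Dong--Song \cite{ds}. It rests on an identity of Schoen--Yau \cite{sy2}.

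\section{Variational origin of the weight}

For a function $V$, set
\[
B_V=(\Delta V)\bg+V\,\overline{\Ric}-\Hess V .
\]
The linearized scalar curvature at $\bg$ is $\dot S(h)=-\Delta\tr h+\diver\diver h-\langle\overline{\Ric},h\rangle$. Integration by parts and the Bianchi identity give, for compactly supported $h$,
\begin{equation}\label{adj}
\int\big(V\dot S(h)+\langle B_V,h\rangle\big)\di v_{\bg}=0,\qquad \diver B_V=\tfrac12V\di\bS .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop_opt}]
Let $h$ be trace-free and vanish on $\partial\Omega$. The metrics $\bg(e^{th}\cdot,\cdot)$ have the same volume form and boundary metric as $\bg$. If $\Omega$ is $m$-rigid, then $\dot S(h)$ and $\dot H(h)$ cannot both be everywhere positive. By the Hahn--Banach theorem there is a non-zero pair of non-negative measures, on $\overline\Omega$ and $\partial\Omega$, annihilating all the pairs $(\dot S(h),\dot H(h))$.

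Let $r$ be the distance from $\partial\Omega$ and take $h=b(r)(\di r^2-\bg/m)$, with $b$ supported near $0$, $b(0)=0$, $b'(0)=1$ and $b''(0)$ large. Then $\dot S(h)$ and $\dot H(h)$ are positive on $\partial\Omega$. So the first measure restricts to a non-zero distribution $V\ge0$ on $\Omega$. By \eqref{adj}, $B_V$ is pure trace, which is \eqref{etype}. Taking the divergence twice in the trace-free part of \eqref{etype} gives an elliptic equation with principal part $\Delta^2V$. Hence $V$ is smooth, and the first claim follows.

Next, let $\overline M=\Sigma\times\R^{m-2}$, where $\Sigma$ is a piece of surface whose curvature satisfies $K>0$ and $\di K\wedge\di|\nabla K|^2\neq0$. Such a surface has no local Killing fields. Suppose that \eqref{etype} holds on a small product set. The mixed components give $V=V_1+V_2$, with $V_1$ defined on $\Sigma$ and $V_2$ on $\R^{m-2}$. The remaining ones read $\Hess V_2=\lambda\delta$ and $\Hess V_1=(\lambda+KV)g_\Sigma$. Thus $\lambda$ depends only on the flat variables, and $\di\lambda+K\di V_2=0$. As $K$ is not constant, $V_2$ is constant and $\lambda=0$. The rotated gradient of $V$ is then a Killing field on $\Sigma$. So $V$ is constant and $KV=0$, a contradiction.
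\end{proof}

From now on $\T=\R^m/(20\mathbb Z)^m$, with coordinates $y$, and $U_r=\T\setminus Q_r$. The positive constants $C,c$, and those implicit in $O(\cdot)$, depend only on $m$. We fix a small $\kappa=\kappa(m)>0$, to be decreased finitely many times.

If $\varepsilon$ is small enough, we can cut off $\bg-\delta$ outside $Q_7$ and assume that $\bg$ is defined on $\T$, with
\[
\|\bg-\delta\|_{C^4(\T)}\le\kappa^2,\qquad \bS\ge0\ \text{ on }Q_7 .
\]
We choose $V\in C^\infty(\T)$ with $\|V-1\|_{C^4}\le C\kappa$ and $V=1+\kappa|y|^2/2$ on $Q_7$. Then
\[
B\doteq B_V=(m-1)\kappa\,\delta+O(\kappa^2)\qquad\text{in }C^2(Q_7).
\]
We abbreviate $\sqrt{\det g_{ab}}$ to $\sqrt g$.

The next lemma shows that for contracting maps the term $\langle B,h\rangle$ in \eqref{adj} has a favourable sign, up to a divergence. Only minors of order $m-1$ and $m$ can be used, since the others are not bounded.

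\begin{lemma}\label{lem_cal}
Let $g=\bg+h$ be a continuous metric on an open set $\mathcal O\subset Q_6$, with $|h|_g\le1/4$. Let $f:(\mathcal O,g)\to(Q_6,\bg)$ be Lipschitz and $(m-1)$-contracting a.e. Set $\xi=f-y$ and $j=\det\partial f$, let $I+K$ be the adjugate matrix of $\partial f$, and put $\Theta^2=|K|^2+(j-1)^2$.

Then $\Theta\le C$. Moreover, there are vector fields $X,X'$, given by fixed functions of $(y,f,\partial f)$, such that $|X|\le C\kappa(\Theta+|\xi|)$, $|X'|\le C|\xi|^2$ and, in the sense of distributions,
\begin{align}
\sqrt{\bg}\,\big[V(\bS\circ f-\bS)+\langle B,h\rangle\big]&\ge\partial_aX^a+c\kappa\Theta^2-C\kappa|h|^2-C\kappa^2|\xi|^2,\label{cal1}\\
|\xi|^2&\le\partial_aX'^a+C\Theta|\xi| .\label{cal2}
\end{align}
\end{lemma}

\begin{proof}
Let $\sigma=(\sqrt{\bg}\circ f)/\sqrt g$, $P=\sigma(I+K)$ and $J=\sigma j$. In oriented orthonormal frames, $P$ and $J$ are the adjugate and the determinant of $\di f$. Hence $P^*g\le\bg\circ f$ and $|J|\le1$, which gives $\Theta\le C$.

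Define the symmetric tensor $D$ by $B=(\tr D+\kappa)\bg-D$, using $\bg$ for traces and indices. Then $D=d\kappa\,\delta+O(\kappa^2)$ in $C^2$, with $d=\frac{m-2}{m-1}>0$. Consequently,
\begin{equation}\label{defects}
\mathcal D_1\doteq D^{ab}(\bg\circ f-P^*g)_{ab}\ge0,\qquad \mathcal D_2\doteq2\kappa(1-J)\ge\kappa(1-J)^2 .
\end{equation}
We write $\simeq$ for equality up to two kinds of terms: a term $\ell(\xi)$, where $\ell$ is a continuous $1$-form depending only on $\bg$ and $V$, and an error
\begin{equation}\label{err}
O\big(\kappa|h|(|h|+\Theta)+\kappa^2|\xi|(|\xi|+|h|+\Theta)\big).
\end{equation}
Taylor expansion in $h$ and $\xi$ gives $V(\bS\circ f-\bS)\simeq0$ and
\begin{equation}\label{taylor}
\begin{split}
\mathcal D_1&\simeq\tr D\tr h-\langle D,h\rangle-2D^b_aK^a_b-D^{ab}\bg(K\partial_a,K\partial_b),\\
\mathcal D_2&\simeq\kappa\tr h-2\kappa(j-1).
\end{split}
\end{equation}

The adjugate of the differential of a Lipschitz map is divergence free (Piola's identity). Hence, for every smooth $F(y,z)\in\R^m$,
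\begin{equation}\label{piola}
\partial_a\big[(I+K)^a_bF^b(y,f)\big]=(I+K)^a_b\,\partial_{y^a}F^b(y,f)+j\,\partial_{z^b}F^b(y,f).
\end{equation}
Let $\Pi^b_a=2\sqrt{\bg}\,D^b_a-2d\kappa\,\delta^b_a$, which is $O(\kappa^2)$ in $C^2$. By integrating in the first variable, choose $\Xi=O(\kappa^2)$ in $C^2$ with $\partial_b\Xi^b=\Pi^b_b+2\kappa(\sqrt{\bg}-1)$. Set
\begin{align*}
F(y,z)&=2d\kappa\,y+\tfrac{2\kappa}{m}z+\Pi(y)(y-z)+\Xi(z),\\
X&=(I+K)F(y,f)-F(y,y).
\end{align*}
Then $|X|\le C\kappa(\Theta+|\xi|)$. On the diagonal, $\partial_{y^a}F^b=2\sqrt{\bg}\,D^b_a$ and $\partial_{z^b}F^b=2\kappa\sqrt{\bg}$. The first and second $z$-derivatives of $\partial_{y^a}F^b$ and $\partial_{z^b}F^b$ are $O(\kappa^2)$. So \eqref{piola} yields
\[
\partial_aX^a\simeq2\sqrt{\bg}\,\big[D^b_aK^a_b+\kappa(j-1)\big].
\]
Combining this with \eqref{taylor},
\begin{equation}\label{ident}
\sqrt{\bg}\,\big[V(\bS\circ f-\bS)+\langle B,h\rangle\big]\simeq\partial_aX^a+\sqrt{\bg}\,\big[\mathcal D_1+\mathcal D_2+D^{ab}\bg(K\partial_a,K\partial_b)\big].
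\end{equation}

We claim that the form $\ell$ hidden in \eqref{ident} vanishes. Let $f$ be the flow at time $t$ of a vector field $\zeta$ compactly supported in $Q_6$, and take $g=f^*\bg$. Then $\mathcal D_1=\mathcal D_2=0$, while $h,\xi,\Theta$ are of order $t$. Integrating \eqref{ident} and differentiating at $t=0$, we get from \eqref{adj}
\[
\int\ell(\zeta)\,\di y=\int\big(V\di\bS(\zeta)+\langle B,\mathcal L_\zeta\bg\rangle\big)\di v_{\bg}=0 .
\]
As $\zeta$ is arbitrary, $\ell=0$.

By \eqref{defects} and $|J-j|\le C(|h|+\kappa^2|\xi|)$, the last bracket in \eqref{ident} is at least $c\kappa\Theta^2-C\kappa|h|^2-C\kappa^2|\xi|^2$. Young's inequality applied to \eqref{err} now gives \eqref{cal1}.

Finally, let $X'^a=y^1|\xi|^2(I+K)^a_1$. By \eqref{piola},
\[
\partial_aX'^a=|\xi|^2(1+K^1_1)+2y^1\big((j-1)\xi^1-K^a_1\xi^a\big).
\]
Since $|\xi|\le C$, this proves \eqref{cal2}.
\end{proof}

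\section{A Hessian estimate}

Let $N$ be a closed connected manifold obtained from $\T$ by replacing $\overline{Q}_1$ with another compact manifold. For $r\ge1$ we regard $U_r$ as a subset of $N$, and we set $N_r=N\setminus U_r$. No constant $C$ below depends on $N$. We need the solution of the Geroch conjecture.

\begin{theorem}[Theorem A in \cite{bz}]\label{thm_ger}
A closed oriented $m$-manifold with a continuous map of non-zero degree to the $m$-torus has no metric of positive scalar curvature.
\end{theorem}

This is due to Schoen--Yau \cite{sy1} for $m\le7$ and to Gromov--Lawson \cite{gl} for spin manifolds; see also \cite{bw}. It applies to $N$, or to its orientable double cover, by collapsing the complement of one copy of $U_1$. Therefore, setting $a=\frac{4(m-1)}{m-2}>4$,
\begin{equation}\label{ger}
\text{for each smooth metric $G$ on $N$, the operator $-a\Delta_G+S_G$ is not positive.}
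\end{equation}

In local coordinates,
\begin{equation}\label{PQ}
S_k\sqrt k=\partial_a\mathcal P^a(k)+\mathcal Q(k),
\end{equation}
where $\mathcal P$ is linear and $\mathcal Q$ is quadratic in $\partial k$, with coefficients that are smooth functions of $k$. For a Lipschitz metric $k$, this defines the distributional scalar curvature $\langle S_k,\cdot\rangle$, which acts on Lipschitz functions \cite{lf}.

\begin{proposition}\label{prop_hess}
There is $\mu_0=\mu_0(m)>0$ with the following property. Let $k$ be a Lipschitz metric on $N$ with $k=\delta$ on $U_3$. Suppose that, for some $\mu\in(0,\mu_0]$ and all Lipschitz $u$,
\begin{equation}\label{spec}
\langle S_k,u^2\rangle+\int_N|\nabla u|^2\ge-\mu\int_{U_4}u^2 .
\end{equation}
Then there are a smooth map $x:N\to(\T,\delta)$ and a Lipschitz function $\chi:N\to[0,1]$ such that $x=\id$ and $\chi=1$ on $U_5$, $x(N_5)\subset Q_6$, and
\[
|k-x^*\delta|_k\le\tfrac1{20}\ \text{ on }\{\chi>0\},\qquad \int_{\{\chi>0\}}\big(|\nabla\di x|^2+|\nabla\chi|^2\big)\le C\mu .
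\]
\end{proposition}

\begin{proof}
Approximate $k$, uniformly and in $W^{1,2m}$, by smooth metrics equal to $\delta$ on $U_{3.1}$. By \eqref{PQ} and Sobolev's inequality, the left-hand side of \eqref{spec} changes by $o(1)\|u\|_{H^1}^2$. Since $N$ is connected, $\int_N|\nabla u|^2+\int_{U_4}u^2$ is equivalent to the squared $H^1$ norm. Moreover, the Christoffel symbols converge in $L^2$, and the conclusion bounds $|\di x|$ on $\{\chi>0\}$.

It is therefore enough to prove the statement, with $1/40$ in place of $1/20$, for a smooth $k$ equal to $\delta$ on $U_{3.1}$ and satisfying
\begin{equation}\label{spec2}
\int_N\big(S_ku^2+2|\nabla u|^2\big)\ge-2\mu\int_N\theta u^2 .
\end{equation}
Here $0\le\theta\le1$ is a fixed smooth function supported in $U_{3.7}$ and equal to $1$ on $U_4$. We divide the argument into four steps.

\medskip
\noindent\textbf{Step 1.} Minimize $\int(a|\nabla u|^2+S_ku^2)$ under the constraint $\int\theta u^2=\int\theta$. By \eqref{spec2}, minimizing sequences are bounded in $H^1$. So there is a smooth minimizer $\phi>0$, and
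\[
-a\Delta\phi+S_k\phi=\lambda\theta\phi,\qquad\lambda\ge-2\mu .
\]
By \eqref{ger} we have $\lambda\le0$, and then \eqref{spec2} gives
\begin{equation}\label{phi}
\int_N|\nabla\phi|^2\le C\mu .
\end{equation}
Poincar\'e's inequality on $U_{3.1}$, the normalization and interior elliptic estimates imply $\|\phi-1\|_{C^5(U_{3.2})}\le C\sqrt\mu$. For small $\mu_0$, the metric $\gamma=\phi^{4/(m-2)}k$ thus satisfies
\[
S_\gamma\ge-3\mu\theta\ \text{ on }N,\qquad\|\gamma-\delta\|_{C^5(U_{3.2})}\le C\sqrt\mu .
\]

\medskip
\noindent\textbf{Step 2.} Fix a smooth $\vartheta$ with $\vartheta=0$ on $N_{3.3}$ and $\vartheta=1$ on $U_{3.4}$. For $1\le i\le m$, let $\omega_i$ be the closed $1$-form equal to $\di(\vartheta y^i)$ on $N_4$ and to $\di y^i$ on $U_4$. We solve
\begin{equation}\label{mse}
\diver_\gamma(\alpha_i/W_i)=0,\qquad\alpha_i=\omega_i+\di v_i,\qquad W_i=\sqrt{1+|\alpha_i|_\gamma^2},
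\end{equation}
for $v_i\in C^\infty(N)$, by the continuity method applied to $t\omega_i$, $t\in[0,1]$.

The linearized operator is invertible modulo constants. The graph of a solution is a closed connected minimal hypersurface of $\big(N\times\R,\gamma+(\di z+t\omega_i)^2\big)$, a space which is locally a Riemannian product. By convexity of the area, the volume of the graph is at most that of $\{z=0\}$. The monotonicity formula \cite{simon} bounds from below the volume of the graph in balls of a fixed radius centred on it. Hence the oscillation of $v_i$ is bounded. The interior gradient estimate for minimal graphs \cite[Theorem 1.1]{spruck} and elliptic regularity then give the required compactness.

Over the unmodified part of the torus, the same reasoning gives bounds depending only on $m$. Indeed,
\[
\int_N(W_i-1)\,\di v_\gamma\le\int_N\Big(\sqrt{1+|\omega_i|_\gamma^2}-1\Big)\di v_\gamma\le C,
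\]
so the graph over $U_{3.2}$ has volume at most $C$. Since $U_{3.4}$ is connected, the oscillation of $v_i$ on it is at most $C$. Normalizing $v_i$ to have mean zero on $U_4$, we obtain
\begin{equation}\label{vC4}
\|v_i\|_{C^4(U_{3.6})}\le C .
\end{equation}

\medskip
\noindent\textbf{Step 3.} The graph has induced metric $G_i=\gamma+\alpha_i\otimes\alpha_i$ and second fundamental form $\II_i=\nabla^\gamma\alpha_i/W_i$. The Gauss equation and the Jacobi equation for $W_i^{-1}$ give the identity of \cite{sy2},
\[
S_{G_i}-2W_i\,\Delta_{G_i}W_i^{-1}=S_\gamma+|\II_i|^2 .
\]
Multiply by $u^2$ and integrate by parts. With norms and volume taken in $G_i$, we find
\[
\int_N\big(S_{G_i}u^2+2|\nabla u|^2\big)\ge\int_N\big(|\II_i|^2-3\mu\theta\big)u^2 .
\]
By \eqref{ger}, some $u\not\equiv0$ then satisfies $\int(2|\nabla u|^2+|\II_i|^2u^2)\le3\mu\int\theta u^2$. Let $u_i>0$ minimize the left-hand side under the constraint $\int\theta u^2=\int\theta$. Then
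\begin{equation}\label{ui}
\int_N\big(|\nabla u_i|^2+|\II_i|^2u_i^2\big)\di v_{G_i}\le C\mu .
\end{equation}

By \eqref{vC4}, $u_i$ solves on $U_{3.6}$ a uniformly elliptic equation with coefficients bounded in $C^2$. There it is $C\sqrt\mu$-close to $1$ in $L^2$, and it is bounded in $C^1(U_{3.8})$. Hence $|u_i-1|\le1/4$ on $U_4$ if $\mu_0$ is small. It follows from \eqref{ui} that $\int_{U_4}|\partial^2v_i|^2\le C\mu$.

For $l\ne n$, the function $\partial_lv_i$ has mean zero on the slab $\{4\le|y^n|\le10\}\subset U_4$, by periodicity. Two applications of Poincar\'e's inequality give
\begin{equation}\label{vH2}
\|v_i\|_{H^2(U_4)}^2\le C\mu .
\end{equation}
By interpolation with \eqref{vC4}, $\|v_i\|_{C^1(U_4)}$ is as small as we wish when $\mu_0$ is small.

\medskip
\noindent\textbf{Step 4.} Define $x^i=\vartheta y^i+v_i$ on $N_4$ and $x^i=y^i+\rho v_i$ on $U_4$, where $\rho$ is a fixed cut-off with $\rho=1$ on $Q_{4.2}$ and $\rho=0$ on $U_5$. On $N_4$ we have $\di x^i=\alpha_i$, so the maximum principle for \eqref{mse} gives $|x^i|<5$ there. Thus $x(N_5)\subset Q_6$. Set
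\[
\varpi=\max\big\{4|\phi-1|,\ 4|u_1-1|,\dots,4|u_m-1|,\ 80|k-x^*\delta|_k\big\}
\]
and $\chi=\min\{1,(2-\varpi)_+\}$.

On $U_4$ we have $\chi=1$, and the required integral bound follows from \eqref{vH2}. On $N_4\cap\{\chi>0\}$, the functions $\phi,u_i$ lie in $[1/2,3/2]$ and $|\alpha_i|\le C$. So the metrics $k,\gamma,G_i$ are uniformly equivalent there, and
\[
|\nabla\di x|+|\nabla\chi|\le C\Big(|\nabla\phi|+\sum_i\big(|\nabla u_i|+|\II_i|u_i\big)\Big).
\]
We conclude by \eqref{phi} and \eqref{ui}.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}

Let $f:M\to\overline\Omega$ be $(m-1)$-contracting and satisfy \eqref{comp}. Glue $M$ to $\T\setminus\Omega$ along $f|_{\partial M}$, using normal collars. We obtain a closed connected manifold $N$ with a Lipschitz metric, still called $g$, which equals $\bg$ on $U_1$. Extend $f$ by the identity to a Lipschitz map $N\to\T$.

The singular part of the scalar curvature of $g$ is the non-negative measure with density $2(m-1)(H_g-\bar H\circ f)$ on $\partial M$; see \cite{miao,lf}. Hence
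\begin{equation}\label{distr}
S_g\ge\bS\circ f\qquad\text{on $N$, in the sense of distributions.}
\end{equation}
Unless otherwise stated, norms and integrals refer to $g$.

For $r\in\{2,5\}$, an \emph{$r$-chart} is a pair $(x,\chi)$, with $x:N\to(\T,\bg)$ smooth and $\chi:N\to[0,1]$ Lipschitz, such that
\begin{gather*}
x=\id\ \text{ and }\ \chi=1\ \text{ on }U_r,\qquad x(N_r)\subset Q_6,\\
h\doteq g-x^*\bg\ \text{ satisfies }\ |h|\le\tfrac14\ \text{ on }\{\chi>0\}.
\end{gather*}
Its energy density and its energy are
\[
e=\mathbf 1_{\{\chi>0\}}\big(|\nabla\di x|^2+|\nabla\chi|^2\big),\qquad E=\int_Ne .
\]
On $\{\chi>0\}$ the map $x$ is a local diffeomorphism, not necessarily injective. It provides local coordinates $y$, unique up to translations, in which $|\partial h|\le C(|\nabla\di x|+|h|)$.

There is a $2$-chart with energy at most a constant $E_0=E_0(m)$. Indeed, take $x=\id$ on $U_{1.3}$, extended to $N_{1.3}$ by a cut-off, and let $\chi$ be a cut-off vanishing on $N_{1.4}$.

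\begin{lemma}\label{lem_poin}
Let $(x,\chi)$ be a chart. If $F$ is Lipschitz and vanishes on $U_5\cup\{\chi=0\}$, then $\int_NF^2\le C\int_N|\nabla F|^2$.
\end{lemma}

\begin{proof}
Replacing $F$ with $(|F|-t)_+$ and letting $t\to0$, we may assume that $F$ has compact support in $N_5\cap\{\chi>0\}$. There the flat metric $x^*\delta$ is uniformly equivalent to $g$. The vector field $y^1\partial_1$ is well defined, with divergence $1$ and length at most $6$ in $x^*\delta$. So, in that metric, $\int F^2\le12\int|F||\partial F|$.
\end{proof}

\begin{lemma}\label{lem_norm}
If there is a $5$-chart with energy $E$, then there is a $2$-chart with energy at most $CE$.
\end{lemma}

\begin{proof}
Let $(x,\chi)$ be the $5$-chart. On $U_1$, where $g=\bg$, the difference $\eta=x-\id$ is a bounded $\R^m$-valued function vanishing on $U_5$. For a large constant $L=L(m)$, set
\[
\psi_1=\min\{1,\,2(1-\chi)+L|\partial\eta|\},\qquad\psi=\min\{1,\,\psi_1+L|\eta|\}.
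\]
On $\{\psi_1<1\}$ we have $\chi>0$ and $|\partial^2\eta|\le C|\nabla\di x|+C\kappa^2\psi$. Therefore
\[
|\nabla\psi_1|\le C\sqrt e+C\kappa^2\psi,\qquad|\nabla\psi|\le|\nabla\psi_1|+C\psi_1 .
\]
Apply Poincar\'e's inequality on $U_1$ to $\psi$ and to $\psi_1$, which vanish on $U_5$. For small $\kappa$ we obtain $\int_{U_1}(\psi^2+|\nabla\psi|^2)\le CE$.

Fix cut-offs $\rho,\rho',\rho''$ with values in $[0,1]$ such that
\begin{itemize}
\item[-] $\rho=1$ on $Q_{1.3}$ and $\rho=0$ on $U_{1.5}$;
\item[-] $\rho'=0$ on $Q_{1.1}$ and $\rho'=1$ on $U_{1.2}$;
\item[-] $\rho''=1$ on $Q_{1.6}$ and $\rho''=0$ on $U_2$.
\end{itemize}
Keep $(x,\chi)$ on $N_1$, and on $U_1$ replace it with
\[
\tilde x=\id+\rho\eta,\qquad\tilde\chi=(1-\rho')\chi+\rho'(1-\rho''\psi).
\]
Consider a point where $\tilde\chi>0$. If it lies in $N_{1.3}$, then $\chi>0$ and $\tilde x=x$. If it lies in $U_{1.5}$, then $\tilde x=\id$. Otherwise $\psi<1$, so that $|\eta|+|\partial\eta|\le1/L$ and $|\nabla\di\tilde x|\le C(\sqrt e+\psi)$.

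Thus $(\tilde x,\tilde\chi)$ is a $2$-chart if $L$ is large. Since $1-\chi\le\psi$, we also have $|\nabla\tilde\chi|\le|\nabla\chi|+C(|\nabla\psi|+\psi)$ on $U_1$. The energy bound follows.
\end{proof}

The core of the argument is the following improvement property.

\begin{proposition}\label{prop_iter}
If there is a $2$-chart with energy $E\le E_0$, then there is a $2$-chart with energy at most $C\kappa E$.
\end{proposition}

\begin{proof}
Let $(x,\chi)$ be the given chart. We may assume $E>0$. We divide the proof into three steps, in which $u$ denotes an arbitrary Lipschitz function on $N$.

\medskip
\noindent\textbf{Step 1.} We cut off the region where the energy concentrates. For $c_0>0$, let $w\ge0$ solve
\begin{equation}\label{eqw}
-\Delta w+\mathbf 1_{U_4}w=c_0e\qquad\text{on }N .
\end{equation}
Since $e$ is bounded, $w$ is Lipschitz. Integration gives $\int_{U_4}w=c_0E$. On $U_2$ we have $e=0$ and $g=\bg$, so Harnack's inequality gives $w\le Cc_0E$ on $U_3$. We fix $c_0=c_0(m)$ so that $w\le1$ on $U_3$.

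We now use $1+w$ as a ground state. Testing \eqref{eqw} with $u^2/(1+w)$ and applying Young's inequality,
\begin{equation}\label{hardy0}
\int_N\Big(\frac{c_0e}{1+w}+\frac{|\nabla w|^2}{2(1+w)^2}\Big)u^2\le2\int_N|\nabla u|^2+CE\int_{U_4}u^2 .
\end{equation}
Define
\begin{gather*}
\varrho=3(1-\chi)+(w-1)_+,\qquad\chi_1=\min\{1,(2-\varrho)_+\},\\
\ee=\mathbf 1_{\{\varrho\le2\}}\big(|h|^2+|\partial h|^2+\varrho^2+|\nabla\varrho|^2\big).
\end{gather*}
Note that $\varrho=0$ on $U_3$, and that $\chi>0$ and $w<4$ on $\{\varrho<3\}$. The function $F=u(3-\varrho)_+(|h|+\varrho)$ satisfies
\[
|\nabla F|\le C|\nabla u|+C|u|\,\mathbf 1_{\{\varrho<3\}}\big(\sqrt e+|\nabla w|\big),
\]
and $|F|\ge|u|(|h|+\varrho)$ on $\{\varrho\le2\}$. Lemma \ref{lem_poin} and \eqref{hardy0} therefore give
\begin{equation}\label{hardy}
\int_N\ee\,u^2\le C\int_N|\nabla u|^2+CE\int_{U_4}u^2 .
\end{equation}
In particular $\int_N\ee\le CE$. We also record that
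\begin{equation}\label{trans}
\ee\ge1+|\partial h|^2+|\nabla\chi_1|^2\qquad\text{on }\{0<\chi_1<1\}.
\end{equation}

\medskip
\noindent\textbf{Step 2.} Define the Lipschitz metric
\[
k=g-\chi_1\,x^*(\bg-\delta).
\]
It equals $\delta$ on $U_3$, and $|k-g|\le C\kappa^2$. We claim that
\begin{equation}\label{claim}
\langle S_k,u^2\rangle\ge-C\sqrt\kappa\int_N|\nabla u|^2-C\kappa E\int_{U_4}u^2 .
\end{equation}

We work on $\{\chi>0\}$ in the coordinates given by $x$. We write $\bg,\bS,V,B$ for their pull-backs by $x$, and we set $V_1=1+\chi_1(V-1)$. By \eqref{PQ},
\begin{equation}\label{Y0Z0}
S_k\sqrt k-V_1S_g\sqrt g+\chi_1\big(V_1\bS\sqrt g-\langle B,h\rangle\sqrt{\bg}\big)=\partial_aY_0^a+Z_0,
\end{equation}
where
\begin{align*}
Y_0&=\mathcal P(k)-V_1\mathcal P(g),\\
Z_0&=\mathcal Q(k)-V_1\mathcal Q(g)+\mathcal P^a(g)\,\partial_aV_1+\chi_1\big(V_1\bS\sqrt g-\langle B,h\rangle\sqrt{\bg}\big).
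\end{align*}
Both vanish a.e. on $\{\chi_1=0\}$, so \eqref{Y0Z0} holds on all of $N$. Moreover,
\begin{equation}\label{crude}
|Y_0|\le C\kappa\big(1+|\partial h|+|\partial\chi_1|\big),\qquad|Z_0|\le C\kappa\big(1+|\partial h|^2+|\partial\chi_1|^2\big).
\end{equation}

Consider these expressions for $\chi_1\equiv1$, so that $k=\delta+h$ and $g=\bg+h$. They are polynomials in $\partial h$ of degree one and two, respectively. Their coefficients depend smoothly on $h$ and on the $2$-jet of $(\bg,V)$, and vanish when $(\bg,V)=(\delta,1)$. Hence the coefficients and their first two derivatives in $h$ are $O(\kappa)$. Let $Y^{(0)},Z^{(0)}$ and $Y^{(1)},Z^{(1)}$ be the parts of order zero and one in $(h,\partial h)$.

The left-hand side of \eqref{Y0Z0} vanishes for $h=0$, so $Z^{(0)}=-\partial_aY^{(0)a}$. Its linear part is
\[
\partial_a\partial_bh_{ab}-\partial_a\partial_ah_{bb}-\big(V\dot S(h)+\langle B,h\rangle\big)\sqrt{\bg},
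\]
which by \eqref{adj} has zero integral for every compactly supported $h$. So the same is true of $Z^{(1)}$. Writing $Z^{(1)}=b_0\cdot h+b^a\cdot\partial_ah$, we deduce $b_0=\partial_ab^a$, where $|b^a|\le C\kappa$. Consequently the field $\Sigma^a=-Y^{(0)a}+b^a\cdot h$ satisfies $\partial_a\Sigma^a=Z^{(0)}+Z^{(1)}$.

Returning to the actual $\chi_1$, set $Y=Y_0+\chi_1\Sigma$ and $Z=Z_0-\partial_a(\chi_1\Sigma^a)$. The right-hand side of \eqref{Y0Z0} equals $\partial_aY^a+Z$, and
\[
|Y|\le C\kappa\sqrt\ee,\qquad|Z|\le C\kappa\,\ee\qquad\text{a.e. on }N.
\]
On $\{\chi_1=1\}$ these bounds follow from Taylor's formula. On $\{0<\chi_1<1\}$ they follow from \eqref{crude} and \eqref{trans}.

We test \eqref{Y0Z0} with $u^2$ and use \eqref{distr}. Since $\{\chi_1<1\}\subset N_3$, the hypothesis $\bS\ge0$ gives $\bS\circ f\ge\chi_1\,\bS\circ f$ on $N$. Let $\xi=f-x$, which is $\R^m$-valued, bounded, and zero on $U_2$. On $\{\chi_1>0\}$ we have
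\[
|\bS\circ f-\bS|\le C\kappa^2|\xi|,\qquad|V_1\sqrt g-V\sqrt{\bg}|\le C\sqrt\ee .
\]
We obtain
\begin{equation}\label{mid}
\begin{split}
\langle S_k,u^2\rangle\ge{}&\int\chi_1u^2\big[V(\bS\circ f-\bS)+\langle B,h\rangle\big]\sqrt{\bg}\,\di y\\
&-C\kappa^2\int\chi_1^2|\xi|^2u^2-C\kappa\int\big(\ee u^2+|\nabla u|^2\big).
\end{split}
\end{equation}

Next, apply Lemma \ref{lem_cal} in the local coordinates on $N_3\cap\{\chi>0\}$. The fields $X,X'$ are globally defined there, and $h,\xi,\Theta,X,X'$ all vanish on $U_2$. Testing \eqref{cal2} with $\chi_1^2u^2$ and using Young's inequality,
\begin{equation}\label{xi}
\int\chi_1^2|\xi|^2u^2\le C\int\big(\chi_1^2\Theta^2u^2+|\nabla u|^2+\ee u^2\big).
\end{equation}
We then test \eqref{cal1} with $\chi_1u^2$. By \eqref{trans},
\[
|X||\nabla\chi_1|\le C\kappa\,\ee,\qquad\chi_1|\xi|^2\le\chi_1^2|\xi|^2+C\ee,
\]
and moreover
\[
\chi_1|X||u||\nabla u|\le C\kappa^{3/2}\chi_1^2(\Theta^2+|\xi|^2)u^2+C\sqrt\kappa\,|\nabla u|^2 .
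\]
Inserting these bounds and \eqref{xi} into \eqref{mid},
\[
\langle S_k,u^2\rangle\ge(c\kappa-C\kappa^{3/2})\int\chi_1^2\Theta^2u^2-C\sqrt\kappa\int|\nabla u|^2-C\kappa\int\ee u^2 .
\]
The first term is non-negative for small $\kappa$. Hence \eqref{claim} follows from \eqref{hardy}.

\medskip
\noindent\textbf{Step 3.} For small $\kappa$, \eqref{claim} gives \eqref{spec} with $\mu=C\kappa E\le\mu_0$. Let $(x',\chi')$ be the pair provided by Proposition \ref{prop_hess}. Since $k-g$ and $\bg-\delta$ are $O(\kappa^2)$, it is a $5$-chart. Denote by $\nabla^k\di x'$ the Hessian of $x':(N,k)\to(\T,\delta)$, and set
\[
e'=\mathbf 1_{\{\chi'>0\}}\big(|\nabla^k\di x'|^2+|\nabla\chi'|^2\big),\qquad\text{so that }\int_Ne'\le C\kappa E .
\]
It remains to estimate the Hessian of $x'$ with respect to $g$ and $\bg$.

The difference $\eta=x'-x$ is $\R^m$-valued, bounded, and zero on $U_5$. Put
\[
\psi_1=\min\{1,\,\varrho+|\di\eta|_k\},\qquad\psi=\min\{1,\,\psi_1+|\eta|\}.
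\]
On $\{\psi_1<1\}$ we have $k=\delta+h$ in the coordinates given by $x$, so $|\nabla^k\di x|\le C|\partial h|$. Hence, on $\{\chi'>0\}$,
\[
|\nabla\psi_1|\le C\big(\sqrt\ee+\sqrt{e'}\big),\qquad|\nabla\psi|\le|\nabla\psi_1|+C\psi_1 .
\]
Applying Lemma \ref{lem_poin} for the chart $(x',\chi')$, first to $\chi'\psi_1$ and then to $\chi'\psi$, we get
\begin{equation}\label{psi}
\int_N\chi'^2\psi^2\le CE .
\end{equation}

In terms of Christoffel symbols,
\[
\nabla\di x'=\nabla^k\di x'+\di x'(\Gamma_k-\Gamma_g)+\bar\Gamma(x')(\di x',\di x').
\]
We claim that the sum of the last two terms is $O\big(\kappa^2(\psi+\sqrt\ee)\big)$ a.e. on $\{\chi'>0\}$. Where $\varrho\ge1$, this holds because $\psi=1$ and $|\Gamma_k-\Gamma_g|\le C\kappa^2(1+\sqrt\ee)$. Where $\varrho<1$, in the coordinates given by $x$ we have
\[
\Gamma_g-\Gamma_k=\bar\Gamma(x)+O\big(\kappa^2(|h|+|\partial h|)\big).
\]
There the two terms containing $\bar\Gamma$ cancel up to $O\big(\kappa^2(|\eta|+|\di\eta|)\big)=O(\kappa^2\psi)$. This proves the claim.

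By \eqref{psi}, the $5$-chart $\big(x',(2\chi'-1)_+\big)$ has energy at most $C\kappa E+C\kappa^4E$. Lemma \ref{lem_norm} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Choose $\kappa$ so that the factor $C\kappa$ in Proposition \ref{prop_iter} is at most $1/2$. By iteration, there are $2$-charts $(x_i,\chi_i)$ with energies $E_i\to0$. Since $N$ is a fixed connected manifold and $\chi_i=1$ on $U_2$, we have $\chi_i\to1$ in $H^1(N)$. Lemma \ref{lem_poin} applied to $\chi_i|h_i|$ gives $\int\chi_i^2|h_i|^2\to0$.

Fix a smooth vector field on $Q_7$ with $\bg$-divergence equal to $1$, and pull it back by $x_i$ to $N_3\cap\{\chi_i>0\}$. Multiplying it by $\chi_i^2$ and applying the divergence theorem, we find
\[
\int_{N_3}\chi_i^2\,\di v_{x_i^*\bg}=\vol_{\bg}(Q_3)+O\Big(\int_N|\nabla\chi_i|\Big).
\]
Letting $i\to\infty$ yields $\vol_g(N_3)=\vol_{\bg}(Q_3)$, that is,
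\[
\vol_g(M)=\vol_{\bg}(\Omega).
\]

The map $f:M\to\overline\Omega$ is a diffeomorphism between the boundaries. So it has degree one modulo $2$, and it is onto. Its Jacobian $s_1\cdots s_m$ is at most $1$. By the area formula, the Jacobian is identically $1$ and almost every point has exactly one preimage. From $s_1\cdots s_{m-1}\le1$ we get $s_m\ge1$, hence all singular values equal $1$.

Thus $f$ preserves the metric. It maps the interior of $M$ openly, and therefore injectively, into $\Omega$, and it is bijective on the boundary. Hence $f$ is an isometry.
\end{proof}

\end{document}
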